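\documentclass[11pt,a4paper]{amsart}
\usepackage{a4wide,amsmath,amssymb,amsthm,enumitem}

\newcommand{\R}{\mathbb{R}}
\newcommand{\HM}{\mathcal{H}}
\newcommand{\LM}{\mathcal{L}}
\newcommand{\opA}{\mathcal{A}}
\newcommand{\opB}{\mathcal{B}}
\newcommand{\ball}{\mathbf{B}}
\newcommand{\ud}{\,\mathrm{d}}
\newcommand{\restrict}{\mathbin{\llcorner}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\spt}{spt}
\DeclareMathOperator{\lip}{Lip}

\swapnumbers
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\theoremstyle{definition}
\newtheorem{defin}[thm]{Definition}
\setlist[enumerate,1]{label=(\alph*), ref=(\alph*), leftmargin=*}

\title{Creases of functions of bounded Hessian via summable beta numbers}
\author{Claude}
\date{Autonomous unpublished manuscript}

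\begin{document}

\begin{abstract}
We determine the sets along which the gradient of a function of bounded Hessian can jump. A subset of $\R^n$ of finite $n-1$ dimensional measure occurs if and only if its beta numbers are summable over scales, with exponent one, almost everywhere. On such a set every integrable jump is attained. The answer is the same for all $\mathbb C$-elliptic operators of order at least two. In contrast to the first order theory, some closed hypersurfaces of class $C^1$ carry no jump at all.
\end{abstract}

\maketitle

\section{Introduction}

Fix $n\ge2$ and put $m=n-1$. A point $a\in\R^n$ is a \emph{jump point} of a locally integrable map $w$ if, as $r\downarrow0$, the maps $w(a+r\,\cdot)$ converge in $L^1_{\rm loc}$ to a map which takes two distinct constant values on the two sides of a hyperplane through the origin. A set is \emph{rectifiable} if $\HM^m$ almost all of it is covered by countably many rotated graphs of Lipschitz functions $\R^m\to\R$. The jump points of a function of bounded variation form a rectifiable set \cite[3.78]{AFP00}. There is no further restriction: by the trace theorem of Gagliardo \cite{Gag57}, every integrable function on every rectifiable set is the jump of a function of bounded variation.

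A function $u\in W^{1,1}$ has \emph{bounded Hessian} if $D^2u$ is a finite measure. This class was introduced by Demengel \cite{Dem84} in connection with plastic plates, which fold along the jump set $E$ of $\nabla u$. The Hessian is the sum of an absolutely continuous part, a Cantor part, and a jump part
\[
    f\,\nu\otimes\nu\,\HM^m\restrict E\,,
\]
where $\nu$ is a unit normal of $E$. The absolutely continuous part can be any integrable field of symmetric matrices. This was shown by Fonseca, Leoni, and Paroni \cite{FLP05}, following Alberti \cite{Alb91}; see \cite{DG23} for other operators. We ask which jump parts occur. If $E$ is a smooth hypersurface, every integrable $f$ does \cite{Dem84}. If $u$ is convex, then $E$ is rectifiable of class $C^2$ by a theorem of Alberti \cite{Alb94}. For general $u$ we know of no earlier necessary condition on $E$ beyond rectifiability.

The question has two natural extensions. In both, operators are linear and homogeneous with constant coefficients. An operator $\opB$ of order $k$ is \emph{$\mathbb C$-elliptic} if its symbol $\opB(\xi)$ is injective for all $\xi\in\mathbb C^n\setminus\{0\}$. Examples are $D^k$ and the trace-free Hessian. We write $u\in BV^{\opB}_{\rm loc}$ if $u\in W^{k-1,1}_{\rm loc}$ and $\opB u$ is a Radon measure, and we call the jump points of $D^{k-1}u$ the \emph{crease points} of $u$. See \cite{Arr26} for recent work on the fine structure of such maps.

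Next, an operator $\opA$ has \emph{constant rank} if the rank of $\opA(\xi)$ is the same for all $\xi\in\R^n\setminus\{0\}$. The singular part of a measure annihilated by $\opA$ obeys algebraic constraints, found by De Philippis and Rindler \cite{DR16} and refined in \cite{ADHR19}. For a density $f$ on a rectifiable set the constraint is $\opA(\nu)f=0$. One may ask on which sets it is also sufficient.

We answer these questions in terms of an $L^1$ version of the beta numbers of Jones \cite{Jon90}. For a Radon measure $\mu$ over $\R^n$ let
\[
    \beta_\mu(a,r)=\inf_H\ r^{-m-1}\int_{\ball(a,r)}\dist(b,H)\ud\mu(b)\,,
\]
where $H$ ranges over affine hyperplanes. By the work of Tolsa \cite{Tol15} and Azzam and Tolsa \cite{AT15}, rectifiability of a set of finite measure is equivalent to square summability of the $L^2$ version of these numbers. Decay at a power rate leads to the classes $C^{1,\alpha}$ of Anzellotti and Serapioni \cite{AS94}; see Ghinassi \cite{Ghi20}. Creases correspond to a condition lying between the two.

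\begin{thm}\label{thm:main}
Suppose $E\subseteq\R^n$ is a Borel set with $\HM^m(E)<\infty$, and $\mu=\HM^m\restrict E$, and $\opB$ is a $\mathbb C$-elliptic operator of order $k\ge2$, for instance $\opB=D^2$. The following are equivalent.
\begin{enumerate}
\item\label{i:crease} There is $u\in BV^{\opB}_{\rm loc}(\R^n)$ such that $\mu$ almost every point is a crease point of $u$.
\item\label{i:beta} $\int_0^1\beta_\mu(a,r)\frac{\ud r}{r}<\infty$ for $\mu$ almost all $a$.
\item\label{i:besov} $E$ is rectifiable of the Besov class $B^1_{1,1}$; see~\ref{def:besov}.
\item\label{i:presc} $E$ is rectifiable, and for all $f\in L^1(\mu)$ and $\varepsilon>0$ there is $u\in W^{k-1,1}(\R^n)$ with
\[
    D^ku=f\,\nu^{\otimes k}\mu+g\,\LM^n\,,\qquad \|g\|_{L^1(\R^n)}\le(1+\varepsilon)\|f\|_{L^1(\mu)}\,.
\]
\item\label{i:afree} $E$ is rectifiable, and for every constant rank operator $\opA$ and every $\mu$ integrable map $f$ with $\opA(\nu)f=0$ there is an $\LM^n$ integrable map $g$ with $\opA(f\mu+g\LM^n)=0$.
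\end{enumerate}
\end{thm}

Conditions \ref{i:crease}, \ref{i:besov}, \ref{i:presc} remain equivalent for sets of $\sigma$-finite measure (see~\ref{rem:sigma}), so the theorem describes all jump parts of Hessians. It says nothing about Cantor parts. The next result shows that the conditions are strictly stronger than rectifiability.

\begin{thm}\label{thm:example}
There is a bounded domain $\Omega\subseteq\R^n$ of class $C^1$ such that no subset of $\partial\Omega$ of positive $\HM^m$ measure satisfies the conditions of~\ref{thm:main}. On this domain
\[
    W^{2,1}(\Omega)\cap W^{1,1}_0(\Omega)=W^{2,1}_0(\Omega)\,.
\]
\end{thm}

The closest earlier results concern the Dirichlet problem. Jerison and Kenig \cite{JK95} found a domain of class $C^1$ on which a solution with smooth data has a nonintegrable Hessian. Costabel \cite{Cos19}, building on an example of Filonov, found one on which zero boundary values force a zero normal derivative for functions with more than $1+1/p$ derivatives in $L^p$. Theorem~\ref{thm:example} gives this effect at the endpoint $W^{2,1}$.

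The main step is the necessity of \ref{i:beta}, proved in section~\ref{sec:nec}. At each scale we approximate $u$ by two polynomials, one on each side of a Lipschitz graph. For $\opB=D^2$ they are affine, and near a crease the graph must stay close to the hyperplane on which they agree. The errors are controlled by the mass of $\opB u$ in regions which have bounded overlap as the scale varies, so they add up with exponent one. The summation is the one behind Uspenski\u{\i}'s theorem that traces of $W^{2,1}$ on a hyperplane lie in $B^1_{1,1}$; see \cite{Usp61,LS24}. Here it yields regularity of the surface itself.

Sections~\ref{sec:beta} and~\ref{sec:ext} relate \ref{i:beta} to \ref{i:besov}, using a Marcinkiewicz integral and an extension of Whitney type in the manner of \cite{JW84}. In section~\ref{sec:suff} we combine a regularized distance (cf.~\cite{Lie85}) with the thin layers of \cite{Gag57} to construct creases. The two theorems are proved in sections~\ref{sec:proof} and~\ref{sec:sharp}.

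\section{Notation}

We write $\HM^m$ and $\LM^n$ for the Hausdorff and Lebesgue measures, $\ball(a,r)$ for the closed ball, and $r_j=2^{-j}$. Tensors carry the Euclidean norm. On a rectifiable set, $\nu$ is a fixed Borel choice of unit normal. Points of $\R^n$ are written as $(x,t)\in\R^m\times\R$, and $e_n=(0,1)$. To a Lipschitz function $\gamma:\R^m\to\R$ we always associate
\[
    \lambda=1+\lip\gamma\,,\qquad G(x)=(x,\gamma(x))\,,\qquad \Gamma=G(\R^m)\,.
\]
Unless stated otherwise, constants $C$ depend only on $n$, $\lambda$, and $\opB$.

For a Borel set $A\subseteq\R^m$ let
\[
    \omega_{\gamma,A}(x,r)=\min_L\ r^{-m-1}\int_{A\cap\ball(x,r)}|\gamma-L|\ud\LM^m\,,
\]
where $L$ ranges over affine functions, and let $\omega_\gamma=\omega_{\gamma,\R^m}$. This quantity is a seminorm in $\gamma$, increases with $A$, and is bounded by $C$. If $\ball(x,r)\subseteq\ball(y,s)$, then
\[
    \omega_{\gamma,A}(x,r)\le(s/r)^{m+1}\omega_{\gamma,A}(y,s)\,.
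\]
We may therefore pass freely between integrals in $\ud r/r$ and sums over the radii $r_j$.

\begin{defin}\label{def:besov}
For $h\in C^1_c(\R^m)$ put
\[
    [h]=\int_{\R^m}\int_0^1\omega_h(x,r)\,\frac{\ud r}{r}\ud x\,.
\]
A subset of $\R^n$ is \emph{rectifiable of class $B^1_{1,1}$} if $\HM^m$ almost all of it is covered by countably many rotated graphs of functions $h\in C_c^1(\R^m)$ with $[h]<\infty$.
\end{defin}

Finiteness of $[h]$ means that $h$ belongs to the Besov space $B^1_{1,1}(\R^m)$; see \cite{Dor85}. This explains the name and is not used below.

\section{Affine approximation and beta numbers}\label{sec:beta}

\begin{rem}\label{rem:spread}
If $S\subseteq\ball(x,r)\subseteq\R^m$ is Borel, $\LM^m(S)\ge\theta r^m>0$, and $p$ is affine, then
\[
    r|\nabla p|\le\sup_{\ball(x,r)}|p|\le C(m,\theta)\,r^{-m}\int_S|p|\ud\LM^m\,.
\]
Indeed, let $s>0$ be the supremum and $0<\eta\le\frac12$. If $|p|\le\eta s$ somewhere in the ball, then $|\nabla p|\ge s/(4r)$, so all such points lie in a slab of width $8\eta r$. For small $\eta=\eta(m,\theta)$ they fill at most half of $S$.

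In particular, suppose $A$ fills at least half of $\ball(x,r)$ and $L$ realizes $\omega_{\gamma,A}(x,r)$. Comparing $L$ with the constant $\gamma(x)$, we get $|\nabla L|\le C$ and $|L-\gamma(x)|\le Cr$ on $\ball(x,r)$.
\end{rem}

\begin{lem}\label{lem:omega-beta}
Suppose $\gamma$ is Lipschitz, $E\subseteq\R^n$ is Borel with $\HM^m(E)<\infty$, $\mu=\HM^m\restrict E$, and $A=G^{-1}(E)$ fills at least half of $\ball(x,r)$. Then $\omega_{\gamma,A}(x,r)\le C\beta_\mu(G(x),\lambda r)$.
\end{lem}

\begin{proof}
The distance of $(y,t)$ from a hyperplane $H$ has the form $|p(y)+ct|$, with $p$ affine and $|\nabla p|^2+c^2=1$. Since the projection onto $\R^m$ does not increase $\HM^m$,
\[
    I:=\int_{A\cap\ball(x,r)}|p+c\gamma|\ud\LM^m\le\int_{\ball(G(x),\lambda r)}\dist(b,H)\ud\mu(b)\,.
\]
Let $c_0=c_0(m,\lambda)\in(0,\frac12)$ be small. If $|c|\ge c_0$, then $\omega_{\gamma,A}(x,r)\le c_0^{-1}r^{-m-1}I$. If $|c|<c_0$, then $|\nabla p|\ge\frac12$, and~\ref{rem:spread} applied to $p+c\gamma(x)$ gives $r^{-m-1}I\ge C^{-1}-Cc_0\ge(2C)^{-1}$. This suffices because $\omega_{\gamma,A}$ is bounded.
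\end{proof}

In the opposite direction the measure may be arbitrary. A similar transfer for square sums appears in \cite{Tol15}.

\begin{lem}\label{lem:transfer}
Suppose $\gamma$ is Lipschitz and $\mu$ is a finite Radon measure over $\R^n$. Then for $\LM^m$ almost all $x$
\[
    \int_0^1\omega_\gamma(x,r)\,\frac{\ud r}r<\infty\quad\text{implies}\quad\int_0^1\beta_\mu(G(x),r)\,\frac{\ud r}r<\infty\,.
\]
\end{lem}

\begin{proof}
Let $\sigma$ be the image of $\mu$ under the projection onto $\R^m$. By the maximal theorem, the closed sets
\[
    K=\{x:\sigma(\ball(x,r))\le Mr^m\text{ for all }r>0\}\,,\qquad M=1,2,\ldots,
\]
cover almost all of $\R^m$. Fix a nonempty one and put $\delta=\dist(\cdot,K)$. A covering argument gives $\sigma\restrict K\le CM\LM^m$.

Let $x\in K$ and let $L$ realize $\omega_\gamma(x,2r)$. By~\ref{rem:spread}, the function $F=|\gamma-L|$ satisfies $\lip F\le C$. Hence, for $y\in\ball(x,r)\setminus K$,
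\[
    F(y)\le C\delta(y)^{-m}\int_{\ball(y,\delta(y)/2)}F(z)\ud z+C\delta(y)\,.
\]
For $z$ in this integral we have $z\in\ball(x,2r)$, $\delta(y)\ge\frac23\delta(z)$, and $|y-z|\le\delta(z)$. Moreover $\sigma(\ball(z,\delta(z)))\le M(2\delta(z))^m$. Fubini's theorem, together with the bound for $\sigma\restrict K$, yields
\[
    \int_{\ball(x,r)}F\ud\sigma\le CM\int_{\ball(x,2r)}F\ud\LM^m+C\int_{\ball(x,r)}\delta\ud\sigma\,.
\]
The distance of $b=(y,t)$ from the graph of $L$ is at most $|t-\gamma(y)|+F(y)$. Setting $\Delta(b)=|t-\gamma(y)|+\delta(y)$, we obtain
\[
    \beta_\mu(G(x),r)\le CM\omega_\gamma(x,2r)+Cr^{-m-1}\int_{\ball(G(x),r)}\Delta\ud\mu\,.
\]
As $x\in K$, we have $\Delta(b)+|y-x|\le C|b-G(x)|$. So the integral of the last term in $\ud r/r$ is at most
\[
    C\int_{\{\Delta>0\}}\frac{\Delta(b)}{(\Delta(b)+|y-x|)^{m+1}}\ud\mu(b)\,.
\]
The integral of this expression over $x\in\R^m$ is at most $C\mu(\R^n)$, so it is finite for almost all $x$.
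\end{proof}

\section{A Besov rectifiability criterion for graphs}\label{sec:ext}

\begin{rem}\label{rem:atom}
Let $g\in C_c^2(\R^m)$. Taking $L=0$, or using the Poincar\'e inequality twice, we get
\[
    \int\omega_g(x,r)\ud x\le C\min\{r^{-1}\|g\|_{L^1},\,r\|D^2g\|_{L^1}\}\,.
\]
Hence $[g]\le C(\rho^{-1}\|g\|_{L^1}+\rho\|D^2g\|_{L^1})$ for every $\rho>0$.
\end{rem}

\begin{prop}\label{prop:ext}
Suppose $\gamma$ is Lipschitz, $A\subseteq\R^m$ is Borel, and $\int_0^1\omega_{\gamma,A}(x,r)\frac{\ud r}r<\infty$ for $\LM^m$ almost all $x\in A$. Then $G(A)$ is rectifiable of class $B^1_{1,1}$.
\end{prop}

\begin{proof}
Write $\omega=\omega_{\gamma,A}$. Passing to a subset of $A$ does not increase $\omega$. After splitting $A$ into countably many pieces, we may thus assume that $A$ is bounded and
\begin{equation}\label{eq:intA}
    \int_A\int_0^1\omega(x,r)\,\frac{\ud r}r\ud x<\infty\,.
\end{equation}
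By the theorems of Lebesgue and Egorov, almost all of $A$ is covered by countably many compact sets $K\subseteq A$ with two properties. First, there is $j_0\ge4$ such that $A$ fills at least half of $\ball(x,r)$ whenever $x\in K$ and $r\le4r_{j_0}$. Second,
\begin{equation}\label{eq:tail}
    \lim_{\rho\downarrow0}\ \sup_{x\in K}\int_0^\rho\omega(x,r)\,\frac{\ud r}r=0\,.
\end{equation}
It is enough to find, for each such $K$, a function $h\in C^1_c(\R^m)$ with $[h]<\infty$ and $h=\gamma$ on $K$.

For $j\ge j_0$ let $X_j$ be a maximal $r_j$-separated subset of $K$. For $x\in X_j$ choose smooth functions $\zeta_{j,x}\ge0$ supported in $\ball(x,2r_j)$, with $\sum_x\zeta_{j,x}=1$ on $K$ and $|D^i\zeta_{j,x}|\le Cr_j^{-i}$ for $i\le2$. Let $L_{j,x}$ realize $\omega(x,4r_j)$, and define
\[
    \gamma_j=\sum_{x\in X_j}\zeta_{j,x}L_{j,x}\,,\qquad
    g_j=\sum_{x\in X_j}\sum_{z\in X_{j+1}}\zeta_{j,x}\,\zeta_{j+1,z}\,(L_{j+1,z}-L_{j,x})\,.
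\]
On $K$ we have $g_j=\gamma_{j+1}-\gamma_j$ and, by~\ref{rem:spread}, $|\gamma_j-\gamma|\le Cr_j$.

Suppose $y\in\spt(\zeta_{j,x}\zeta_{j+1,z})$ and $w\in\ball(y,2r_j)$. The balls $\ball(x,4r_j)$ and $\ball(z,4r_{j+1})$ both contain $\ball(z,r_j)$ and both lie in $\ball(w,8r_j)$. Therefore
\[
    \int_{A\cap\ball(z,r_j)}|L_{j+1,z}-L_{j,x}|\ud\LM^m\le Cr_j^{m+1}\omega(w,8r_j)\,.
\]
The supports have bounded overlap, so~\ref{rem:spread} gives
\begin{equation}\label{eq:gj}
    |D^ig_j(y)|\le Cr_j^{1-i}\omega(w,8r_j)\qquad\text{for $i=0,1,2$ and $|w-y|\le2r_j$}\,.
\end{equation}
Note that $\dist(y,K)\le r_j$ for $y\in\spt g_j$.

We use \eqref{eq:gj} twice. First let $w$ be a point of $K$ nearest to $y$. By \eqref{eq:tail}, the series $h=\gamma_{j_0}+\sum_{j\ge j_0}g_j$ converges uniformly together with its gradient. Thus $h\in C^1_c(\R^m)$ and $h=\gamma$ on $K$. Next, average over $w\in A\cap\ball(y,2r_j)$, a set of measure at least $C^{-1}r_j^m$ if $y\in\spt g_j$, and integrate in $y$. With~\ref{rem:atom} this gives
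\[
    [g_j]\le C\bigl(r_j^{-1}\|g_j\|_{L^1}+r_j\|D^2g_j\|_{L^1}\bigr)\le C\int_A\omega(w,8r_j)\ud w\,.
\]
By Fatou's lemma and \eqref{eq:intA}, $[h]\le[\gamma_{j_0}]+\sum_j[g_j]<\infty$.
\end{proof}

\section{Summable flatness along creases}\label{sec:nec}

In this section $\opB$ is $\mathbb C$-elliptic of order $k\ge2$. This class of operators is preserved by rotations of $\R^n$.

\begin{rem}[cf.~\cite{Smi70}]\label{rem:null}
There are an integer $l\ge k$ and an operator $\mathcal D$ of order $l-k$ such that $D^l=\mathcal D\opB$. Indeed, the maximal minors of $\opB(\xi)$ have no common complex zero other than $0$. By the Nullstellensatz, the ideal they generate contains all monomials of some degree $l$. By Cramer's rule, each minor times the identity is a polynomial matrix times $\opB(\xi)$. It remains to take real and homogeneous parts.
\end{rem}

\begin{lem}\label{lem:blowup}
Suppose $\gamma$ is Lipschitz and $u\in BV^{\opB}_{\rm loc}(\R^n)$. At $\HM^m$ almost every crease point $a\in\Gamma$ of $u$, the hyperplane of the jump is the tangent plane of $\Gamma$, and the values $Z^+$ above it and $Z^-$ below it satisfy $(Z^+-Z^-)(e_n,\ldots,e_n)\ne0$.
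\end{lem}

\begin{proof}
For $\HM^m$ almost all $a\in\Gamma$, the tangent plane $T$ exists and $r^{-m}|\opB u|(\ball(a,r)\setminus\Gamma)\to0$; see \cite[2.10.19(4)]{Fed69}. Let such an $a$ be a crease point, and let $w$ be the limit of $D^{k-1}u(a+r\,\cdot)$. By~\ref{rem:null} and scaling, $D^{l-k+1}w=0$ outside $T$. So $w$ is a polynomial on each side of $T$, and it can jump only across $T$.

With $\nu$ the upward normal of $T$, we get $Dw=(Z^+-Z^-)\otimes\nu\,\HM^m\restrict T$. This tensor is symmetric in its $k$ spatial indices, being a limit of $k$-th derivatives. Hence $Z^+-Z^-=v\otimes\nu^{\otimes(k-1)}$ for some vector $v\ne0$. Finally, $\nu\cdot e_n\ge1/\lambda$.
\end{proof}

\begin{prop}\label{prop:nec}
Suppose $\gamma$ is Lipschitz, $U\subseteq\R^n$ is open, and $u\in BV^{\opB}_{\rm loc}(U)$. Then
\[
    \int_0^1\omega_\gamma(x,r)\,\frac{\ud r}r<\infty
\]
for $\LM^m$ almost all $x$ such that $G(x)$ is a crease point of $u$.
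\end{prop}

\begin{proof}
After multiplying by cutoff functions we may assume that $U=\R^n$ and $u$ has compact support. Take $l$ from~\ref{rem:null}. Choose a smooth $\varphi$ supported in $\ball(0,1)$ with $\varphi*p=p$ for all polynomials $p$ of degree less than $l$. Put $\varphi_r=r^{-n}\varphi(\cdot/r)$ and $u_r=u*\varphi_r$. Then
\begin{equation}\label{eq:Dl}
    |D^lu_r(b)|\le Cr^{k-l-n}|\opB u|(\ball(b,r))\qquad\text{for $b\in\R^n$}\,.
\end{equation}
Let $P^\pm_{x,r}$ be the Taylor polynomial of $u_r$ of degree $l-1$ at $b^\pm_{x,r}=G(x)\pm32\lambda re_n$, and set
\[
    Q_{x,r}=\partial_n^{k-2}(P^+_{x,r}-P^-_{x,r})\,.
\]
If $\opB=D^k$, one can take $l=k$, and then $Q_{x,r}$ is affine.

\emph{Step 1: comparison of neighbouring polynomials.}
Define the convex sets
\[
    V^\pm(x,r)=\ball(x,3r)\times\{t:8\lambda r\le\pm(t-\gamma(x))\le64\lambda r\}\,.
\]
Let $W(x,r)$ be the closed $r$-neighbourhood of their union, and put
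\[
    e(x,r)=r^{-m}|\opB u|(W(x,r))\,.
\]
If $(z,t)\in W(x,r)$, then $|z-x|\le4r$ and $\lambda r\le|t-\gamma(z)|\le70\lambda r$. For fixed $(z,t)$ the second condition holds for at most seven radii $r_j$. By Fubini's theorem,
\begin{equation}\label{eq:esum}
    \sum_{j\ge0}\int e(x,r_j)\ud x\le C|\opB u|(\R^n)<\infty\,.
\end{equation}

Let $y\in\ball(x,r)$. The points $b^\pm_{x,r}$, $b^\pm_{y,r}$, and $b^\pm_{x,r/2}$ lie in $V^\pm(x,r)$. By \eqref{eq:Dl} and Taylor's theorem,
\[
    |u_r-P^\pm_{x,r}|+|u_r-P^\pm_{y,r}|+|u_{r/2}-P^\pm_{x,r/2}|\le Cr^{k-1}e(x,r)\qquad\text{on $V^\pm(x,r)$}\,.
\]
The mollifiers reproduce these polynomials, and $u_r*\varphi_{r/2}=u_{r/2}*\varphi_r$. It follows that the three polynomials differ from one another by at most $Cr^{k-1}e(x,r)$ on $\ball(b^\pm_{x,r},r)$. All norms on polynomials of degree less than $l$ are equivalent, so for $i=0,1,2$
\begin{equation}\label{eq:compare}
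    |D^i(Q_{y,r}-Q_{x,r})|+|D^i(Q_{x,r/2}-Q_{x,r})|\le Cr^{1-i}e(x,r)\qquad\text{on $\ball(G(x),\lambda r)$}\,.
\end{equation}

\emph{Step 2: $Q_{x,r}$ is small on $\Gamma$.}
Put $q_j(x)=Q_{x,r_j}(G(x))$. Both $P^+_{x,r}$ and $P^-_{x,r}$ are Taylor polynomials of $u_r$ at points of $\ball(G(x),32\lambda r)$. Using \eqref{eq:Dl} on this ball and arguing as above, we get
\[
    |q_j(x)|\le Cr_j^{1-m}|\opB u|(\ball(G(x),33\lambda r_j))\,.
\]
Hence $\|q_j\|_{L^1}\le Cr_j|\opB u|(\R^n)\to0$. On the other hand, $|q_i-q_{i+1}|\le Cr_ie(\cdot,r_i)$ by \eqref{eq:compare}. Telescoping in $L^1$ and using \eqref{eq:esum},
\begin{equation}\label{eq:qsum}
    \sum_{j\ge0}r_j^{-1}\|q_j\|_{L^1}\le C\sum_{j\ge0}\sum_{i\ge j}\frac{r_i}{r_j}\int e(x,r_i)\ud x<\infty\,.
\end{equation}

\emph{Step 3: $Q_{x,r}$ is nearly affine.}
Let $s_j(x)$ be the supremum of $|D^2Q_{x,r_j}|$ over $\ball(G(x),\lambda r_j)$. By \eqref{eq:compare}, $s_{j+1}(x)\le s_j(x)+Cr_j^{-1}e(x,r_j)$. Thus, by \eqref{eq:esum},
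\begin{equation}\label{eq:ssum}
    \sum_{j\ge0}r_js_j(x)\le2s_0(x)+C\sum_{j\ge0}e(x,r_j)<\infty\qquad\text{for almost all $x$}\,.
\end{equation}

\emph{Step 4: conclusion.}
Put $c_j(x)=\partial_nQ_{x,r_j}(G(x))$. The first order Taylor polynomial of $Q_{x,r_j}$ at $G(x)$, evaluated at $G(y)$, equals $c_j(x)\gamma(y)$ plus an affine function of $y$. For $y\in\ball(x,r_j)$, by \eqref{eq:compare}, its norm is at most
\[
    |q_j(y)|+Cr_je(x,r_j)+Cr_j^2s_j(x)\,.
\]
Taking the component in the direction of $c_j(x)$, we obtain
\[
    |c_j(x)|\,\omega_\gamma(x,r_j)\le r_j^{-m-1}\int_{\ball(x,r_j)}|q_j|\ud\LM^m+Ce(x,r_j)+Cr_js_j(x)\,.
\]
By \eqref{eq:esum}, \eqref{eq:qsum}, and \eqref{eq:ssum}, the right side is summable in $j$ for almost all $x$.

It remains to show that $c_j(x)$ has a nonzero limit whenever $G(x)$ is as in~\ref{lem:blowup}. The balls $\ball(b^\pm_{x,r},r)$ lie above and below the tangent plane at $G(x)$, respectively. So the mean of $|D^{k-1}u-Z^\pm|$ over them tends to $0$, and
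\[
    r^iD^i(D^{k-1}u_r-Z^\pm)(b^\pm_{x,r})\to0\qquad\text{for every $i\ge0$}\,.
\]
Hence $D^{k-1}P^\pm_{x,r}(G(x))\to Z^\pm$, and $c_j(x)\to(Z^+-Z^-)(e_n,\ldots,e_n)\ne0$.
\end{proof}

\section{Existence of functions with a given crease}\label{sec:suff}

In \ref{lem:dist} and~\ref{lem:layer} we fix $h\in C^1_c(\R^m)$ with graph $\Gamma$, and set
\[
    \tau(x,t)=t-h(x)\,,\qquad N(x)=(-\nabla h(x),1)\,,\qquad \nu=N/|N|\,.
\]
Since $\nabla h$ is uniformly continuous, $\omega_h(x,r)\to0$ uniformly in $x$ as $r\downarrow0$.

\begin{lem}\label{lem:dist}
There is a smooth function $d$ on $\{\tau>0\}$ such that $d/\tau\to1$ and $\nabla d(x,t)-N(x)\to0$ uniformly as $\tau\downarrow0$, and
\[
    |D^id(x,t)|\le C_i\,\tau^{1-i}\omega_h(x,4\tau)\qquad\text{for $i\ge2$}\,.
\]
\end{lem}

\begin{proof}
For $j\in\mathbb Z$ mollify the characteristic function of $\{r_j/3<\tau<3r_j/2\}$ at scale $r_j/(20\lambda)$, where $\lambda=1+\lip h$, and divide by the sum over $j$. This gives a smooth partition of unity $\theta_j$ on $\{\tau>0\}$ with $\spt\theta_j\subseteq\{r_j/4\le\tau\le2r_j\}$ and $|D^i\theta_j|\le C_ir_j^{-i}$. Let $\rho_j$ be a standard radial mollifier on $\R^m$ at scale $r_j$, and put
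\[
    d(x,t)=t-\sum_j\theta_j(x,t)\,(h*\rho_j)(x)\,.
\]
For every affine $L:\R^m\to\R$ we have $d-t+L=-\sum_j\theta_j\,((h-L)*\rho_j)$. Hence
\[
    |D^i(d-t+L)(x,t)|\le C_i\,\tau^{-m-i}\int_{\ball(x,4\tau)}|h-L|\ud\LM^m\qquad\text{for $i\ge0$}\,.
\]
For $i\ge2$ let $L$ realize $\omega_h(x,4\tau)$. For $i=0,1$ let $L$ be the first order Taylor polynomial of $h$ at $x$, so that the integral is $o(\tau^{m+1})$ uniformly in $x$.
\end{proof}

\begin{lem}\label{lem:layer}
Suppose $[h]<\infty$, $k\ge2$, $\varepsilon>0$, $\chi\in C_c^\infty(\R^m)$, and $f(x,h(x))=\chi(x)|N(x)|^{k-1}$. Then there is $u\in W^{k-1,1}(\R^n)$ with
\begin{gather*}
    D^ku=f\nu^{\otimes k}\HM^m\restrict\Gamma+g\LM^n\,,\\
    \|g\|_{L^1}+\|u\|_{W^{k-1,1}}\le(1+\varepsilon)\int_\Gamma|f|\ud\HM^m\,.
\end{gather*}
\end{lem}

\begin{proof}
We may assume $\chi\ne0$. We first choose a smooth profile $\psi:[0,\infty)\to\R$ with
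\[
    \psi(s)=\frac{s^{k-1}}{(k-1)!}\ \text{ near $0$}\,,\qquad \psi=0\ \text{ on $[2,\infty)$}\,,\qquad \int_0^\infty|\psi^{(k)}|<1+\varepsilon\,.
\]
To find it, take a smooth nonincreasing function equal to $1$ near $0$ and to $0$ on $[\eta,\infty)$. Its moments of orders $0,\ldots,k-2$ are $O(\eta)$. Cancel them by subtracting a combination, with coefficients $O(\eta)$, of $k-1$ fixed functions in $C_c^\infty(1,2)$. For small $\eta$, integrating the result $k-1$ times from $0$ gives $\psi$.

Put $\psi_\delta(s)=\delta^{k-1}\psi(s/\delta)$. From now on constants may depend on $h$, $\chi$, $\psi$, and $k$, but not on $\delta$. For small $\delta$, on the strip $\{0<\tau<4\delta\}$ we have $\frac34\tau\le d\le2\tau$, $|\nabla d|\le C$, and $\partial_nd\ge\frac12$. Let $v_\delta=\psi_\delta\circ d$ on this strip and $v_\delta=0$ elsewhere. It vanishes for $\tau\ge3\delta$, so it is smooth on $\{\tau>0\}$.

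For $i\le k$, the tensor $D^iv_\delta$ is the sum of $\psi_\delta^{(i)}(d)(\nabla d)^{\otimes i}$ and of terms of the form
\[
    \psi_\delta^{(q)}(d)\,D^{i_1}d\otimes\cdots\otimes D^{i_q}d\,,\qquad q<i\,,\quad i_1+\cdots+i_q=i\,.
\]
Each such term contains a derivative of $d$ of order at least two, and $|\psi_\delta^{(q)}(d)|\le C\tau^{k-1-q}$ for $q\le k-1$. By~\ref{lem:dist} and the boundedness of $\omega_h$, on the strip we have
\begin{equation}\label{eq:chain}
    \bigl|D^iv_\delta-\psi_\delta^{(i)}(d)(\nabla d)^{\otimes i}\bigr|\le C\tau^{k-1-i}\omega_h(x,4\tau)\qquad\text{for $i\le k$}\,.
\end{equation}

Let $u_\delta(x,t)=\chi(x)v_\delta(x,t)$. By \eqref{eq:chain}, $|D^iu_\delta|\le C\tau^{k-1-i}$ on the strip for $i\le k-1$. Thus $u_\delta\in W^{k-1,1}(\R^n)$, and its norm tends to $0$ with $\delta$. Also by \eqref{eq:chain}, $D^{k-1}u_\delta$ extends continuously from above to $\Gamma$, with values $\chi N^{\otimes(k-1)}$.

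Let $g_\delta$ be the classical $k$-th derivative of $u_\delta$ off $\Gamma$. On the strip,
\[
    \bigl|g_\delta-\chi\,\psi_\delta^{(k)}(d)(\nabla d)^{\otimes k}\bigr|\le C\,\mathbf 1_{\spt\chi}(x)\bigl(1+\tau^{-1}\omega_h(x,4\tau)\bigr)\,.
\]
Because $[h]<\infty$, the integral of the right side over the strip tends to $0$ with $\delta$. In the main term we substitute $s=d(x,t)$ on each vertical line and use~\ref{lem:dist}. This gives
\[
    \lim_{\delta\downarrow0}\|g_\delta\|_{L^1}=\int_0^\infty|\psi^{(k)}|\cdot\int_{\R^m}|\chi||N|^k\ud\LM^m<(1+\varepsilon)\int_\Gamma|f|\ud\HM^m\,.
\]
By the Gauss--Green theorem, $D^ku_\delta=\chi N^{\otimes(k-1)}\otimes\nu\,\HM^m\restrict\Gamma+g_\delta\LM^n$. So $u=u_\delta$ works for small $\delta$.
\end{proof}

\begin{cor}\label{cor:suff}
Every Borel set $E$ which is rectifiable of class $B^1_{1,1}$ satisfies \ref{thm:main}\ref{i:presc} for all $k\ge2$, whether or not $\HM^m(E)$ is finite.
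\end{cor}

\begin{proof}
Split almost all of $E$ into countably many disjoint Borel sets, each contained in a rotated graph $\Gamma$ as in~\ref{def:besov}. Restrict $f$ to each piece and extend it by zero to $\Gamma$. Where the normal of $E$ is opposite to that of $\Gamma$, multiply $f$ by $(-1)^k$.

The densities allowed in~\ref{lem:layer} form a dense linear subspace of $L^1(\HM^m\restrict\Gamma)$. So every element of this space is the sum of a series of such densities whose norms add up to at most $1+\varepsilon$ times its norm. Apply~\ref{lem:layer} to all terms on all graphs and add the results. The functions converge in $W^{k-1,1}$ and their $k$-th derivatives converge in total variation. We obtain \ref{i:presc} with the factor $(1+\varepsilon)^2$, and $\varepsilon$ is arbitrary.
\end{proof}

\section{Proof of the characterization}\label{sec:proof}

We need three published results. For $\opB=D^k$ the first can be replaced by \cite[3.78]{AFP00}.

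\begin{thm}[\cite{Del21}]\label{thm:delnin}
The jump points of a locally integrable function on $\R^n$ form a rectifiable set.
\end{thm}

\begin{thm}[\cite{AT15}]\label{thm:AT}
Suppose $E\subseteq\R^n$ is Borel, $\HM^m(E)<\infty$, and $\mu=\HM^m\restrict E$. If
\[
    \int_0^1\Bigl(\inf_H\ r^{-m-2}\int_{\ball(a,r)}\dist(b,H)^2\ud\mu(b)\Bigr)\frac{\ud r}r<\infty\qquad\text{for $\mu$ almost all $a$}\,,
\]
where $H$ ranges over affine hyperplanes, then $E$ is rectifiable.
\end{thm}

\begin{thm}[\cite{Rai19}]\label{thm:raita}
If $\opA$ has constant rank, there is a homogeneous operator $\mathcal P$ with constant coefficients such that $\ker\opA(\xi)=\operatorname{im}\mathcal P(\xi)$ for all $\xi\in\R^n\setminus\{0\}$.
\end{thm}

We also recall from \cite[3.77]{AFP00} that a map $w$ of locally bounded variation has one-sided approximate limits $w^\pm$ at $\HM^m$ almost every point of a rectifiable Borel set $E$, and
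\begin{equation}\label{eq:trace}
    Dw\restrict E=(w^+-w^-)\otimes\nu\,\HM^m\restrict E\,.
\end{equation}

\begin{proof}[Proof of~\ref{thm:main}]
\ref{i:crease} implies \ref{i:beta}. By~\ref{thm:delnin}, applied to the components of $D^{k-1}u$, almost all of $E$ lies on countably many rotated Lipschitz graphs. On each of them apply~\ref{prop:nec} and then~\ref{lem:transfer}.

\ref{i:beta} implies \ref{i:besov}. In the definition of $\beta_\mu(a,r)$ it suffices to consider hyperplanes meeting $\ball(a,r)$. For these, $\dist(b,H)\le2r$ on the ball. So the infimum in~\ref{thm:AT} is at most $2\beta_\mu(a,r)$, and $E$ is rectifiable. Consider one of the Lipschitz graphs covering $E$ and put $A=G^{-1}(E)$. By the Lebesgue density theorem and~\ref{lem:omega-beta}, the hypothesis of~\ref{prop:ext} holds. Thus $E\cap\Gamma$ is rectifiable of class $B^1_{1,1}$.

\ref{i:besov} implies \ref{i:presc}. This is~\ref{cor:suff}.

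\ref{i:presc} implies \ref{i:crease}. Take $f=1$. By \eqref{eq:trace}, $\mu$ almost every point is a jump point of $D^{k-1}u$. If $\opB$ acts on vector valued maps, multiply $u$ by a nonzero constant vector.

The first four conditions are therefore equivalent. In particular, none of them depends on $k$ or $\opB$.

\ref{i:presc} implies \ref{i:afree}. Take $\mathcal P$ from~\ref{thm:raita}. After composing it with the Laplacian, we may assume its order $k$ is at least two. As $\mathcal P$ has constant rank, the Moore--Penrose inverse $\mathcal P(\xi)^\dagger$ is continuous on the unit sphere. Hence $c=\mathcal P(\nu)^\dagger f$ is $\mu$ integrable and $\mathcal P(\nu)c=f$. Applying \ref{i:presc} to each component of $c$ gives a map $u$ with $\mathcal Pu=f\mu+g\LM^n$ and $g$ integrable. Finally, $\opA\mathcal P=0$.

\ref{i:afree} implies \ref{i:crease}. It suffices to treat $\opB=D^2$. Let $\opA$ act on fields $M$ of symmetric matrices by $(\opA M)_{ijl}=\partial_iM_{jl}-\partial_jM_{il}$. Then $\ker\opA(\xi)=\R\,\xi\otimes\xi$, so $\opA$ has constant rank and we may take $f=\nu\otimes\nu$. By the Poincar\'e lemma, used twice, $f\mu+g\LM^n=D^2u$ for a distribution $u$. A distribution whose gradient is a measure is locally integrable, so $u\in W^{1,1}_{\rm loc}$. Now apply \eqref{eq:trace} to $w=\nabla u$.
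\end{proof}

\begin{rem}\label{rem:sigma}
Suppose $\HM^m\restrict E$ is only $\sigma$-finite. Then \ref{i:crease} implies \ref{i:besov}, by applying~\ref{thm:main} to pieces of finite measure. Next, \ref{i:besov} implies \ref{i:presc} by~\ref{cor:suff}. Finally \ref{i:presc} implies \ref{i:crease}, by taking $f$ positive and integrable. So the jump parts of Hessians are exactly the finite measures $f\nu\otimes\nu\,\HM^m\restrict E$ with $E$ rectifiable of class $B^1_{1,1}$.
\end{rem}

\section{A hypersurface without creases and sharpness}\label{sec:sharp}

The following lemma is a real variable relative of Rudin's bounded analytic function with infinite variation along almost all radii \cite{Rud55}. For a Lipschitz function $w:\R\to\R$ we write $I_w(s)=\int_0^1\omega_w(s,r)\frac{\ud r}r$, with $\omega_w$ defined as above for $m=1$.

\begin{lem}\label{lem:generic}
In the Banach space $X$ of $1$-periodic functions of class $C^1$ on $\R$, those $w$ with $I_w=\infty$ almost everywhere form a residual set.
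\end{lem}

\begin{proof}
For a positive integer $M$ consider the condition
\begin{equation}\label{eq:OM}
    \LM^1\{s\in[0,1]:I_w(s)>M\}>1-1/M\,.
\end{equation}
If $w_i\to w$ uniformly, then $I_w\le\liminf I_{w_i}$ by Fatou's lemma. So \eqref{eq:OM} is stable under small uniform perturbations. By Baire's theorem it suffices to show that it holds on a dense subset of $X$.

Let $w_0\in X$ be smooth, so that $I_{w_0}$ is bounded, and let $\eta>0$. Put $T(s)=\dist(s,\mathbb Z)$. The function $\xi_j(s)=T'(10^js)$ depends only on the $(j+1)$-th decimal digit of $s\in[0,1]$, so $\xi_0,\xi_1,\ldots$ are independent symmetric signs. Set $S_j=\xi_0+\cdots+\xi_{j-1}$. For a large integer $q$, let $\vartheta$ be the first $j$ such that $|S_j|=q^2$ or $j=q^3$. By Kolmogorov's inequality, $\vartheta=q^3$ outside a set of measure at most $1/q$. Define a periodic function by
\[
    v(s)=\varepsilon\sum_{0\le j<\vartheta(s)}10^{-j}T(10^js)\,,\qquad \varepsilon=\eta q^{-2}\,.
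\]
Up to finitely many points of each period, the set $\{\vartheta>j\}$ is a union of intervals $J=[i,i+1]10^{-j}$, and $T(10^js)$ vanishes at their ends. Hence $v$ is continuous, $v'=\varepsilon S_\vartheta$ almost everywhere, and $|v|\le\eta$, $\lip v\le\eta$.

On such an interval $J$, of length $\ell=10^{-j}$, the terms with index less than $j$ are affine. Those with index greater than $j$ add up to at most $\varepsilon\ell/18$. The function equal to $1$ on the middle half of $J$ and to $-1$ on the rest of $J$ is orthogonal to affine functions. Testing with it gives
\[
    \int_J|v-L|\ud\LM^1\ge\bigl(\tfrac18-\tfrac1{18}\bigr)\varepsilon\ell^2\ge\tfrac1{15}\varepsilon\ell^2\qquad\text{for every affine $L$}\,.
\]
So $\omega_v(s,r)\ge\varepsilon/60$ for $s\in J$ and $\ell\le r\le2\ell$. Where $\vartheta=q^3$ we obtain
\[
    I_v\ge\tfrac{\log2}{60}\,\eta\,q^{-2}(q^3-1)\,.
\]
Since $I_{w_0+v}\ge I_v-I_{w_0}$, the function $w_0+v$ satisfies \eqref{eq:OM} for large $q$. It still does after $v$ is mollified at a small scale, and it is then an element of $X$ within distance $2\eta$ of $w_0$.
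\end{proof}

\begin{proof}[Proof of~\ref{thm:example}]
Take $w\in X$ with $I_w=\infty$ almost everywhere, and multiply it by a small positive constant so that $|w|<1$. Set
\[
    \Omega=\{ty:y\in\R^n,\ |y|=1,\ 0\le t<2+w(y_1)\}\,.
\]
Near a point of the unit sphere with $y_1\ne\pm1$, the function $y_1$ is the first coordinate of a smooth chart $x$. In the coordinates $(x,t)$ the boundary of $\Omega$ is the graph of $\gamma(x)=2+w(x_1)$. By Fubini's theorem $\omega_\gamma(x,r)\ge C^{-1}\omega_w(x_1,r/2)$, so $\int_0^1\omega_\gamma(x,r)\frac{\ud r}r=\infty$ for almost all $x$. By~\ref{prop:nec} and \eqref{eq:trace}, a Hessian which is a Radon measure gives no mass to this graph. The chain rule shows that this property survives smooth changes of coordinates. The two remaining points of $\partial\Omega$ are $\HM^m$ null. Therefore
\begin{equation}\label{eq:nomass}
    |D^2u|(\partial\Omega)=0\qquad\text{whenever $D^2u$ is a Radon measure on $\R^n$}\,.
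\end{equation}
In view of \ref{thm:main}\ref{i:presc}, this proves the first assertion.

Now let $u\in W^{2,1}(\Omega)\cap W^{1,1}_0(\Omega)$ and extend it by zero. The extension lies in $W^{1,1}(\R^n)$. Its gradient $\mathbf 1_\Omega\nabla u$ has bounded variation \cite[3.89]{AFP00}, and its Hessian is absolutely continuous off $\partial\Omega$. By \eqref{eq:nomass}, the extension lies in $W^{2,1}(\R^n)$. Using a partition of unity, translating inwards, and mollifying, we conclude that $u\in W^{2,1}_0(\Omega)$. The opposite inclusion is clear.
\end{proof}

\begin{rem}
On this domain, no $u\in W^{1,1}_0(\Omega)$ with $\Delta u$ integrable and $\int_\Omega\Delta u\ne0$ has an integrable Hessian. If $n=2$, every divergence free measure with values in symmetric matrices is the cofactor matrix of a Hessian. By \eqref{eq:nomass} it gives no mass to the curve $\partial\Omega$, although tangential stresses on the curve satisfy the algebraic constraint.
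\end{rem}

\begin{rem}
The hypothesis $k\ge2$ in~\ref{thm:main} cannot be dropped, since $\mathbf 1_\Omega$ has bounded variation and jumps on all of $\partial\Omega$. The factor $1+\varepsilon$ in \ref{thm:main}\ref{i:presc} cannot be replaced by a number less than $1$. Indeed, the measure $D^ku$ has integral zero, so $\|g\|_{L^1}\ge\|f\|_{L^1(\mu)}$ whenever $\nu$ is constant and $f\ge0$.
\end{rem}

\begin{thebibliography}{ADHR19}
\footnotesize

\bibitem[ADHR19]{ADHR19} A.~Arroyo-Rabasa, G.~De~Philippis, J.~Hirsch, and F.~Rindler. Dimensional estimates and rectifiability for measures satisfying linear PDE constraints. \emph{Geom. Funct. Anal.}, 29:639--658, 2019.

\bibitem[AFP00]{AFP00} L.~Ambrosio, N.~Fusco, and D.~Pallara. \emph{Functions of bounded variation and free discontinuity problems}. Oxford University Press, 2000.

\bibitem[Alb91]{Alb91} G.~Alberti. A Lusin type theorem for gradients. \emph{J. Funct. Anal.}, 100:110--118, 1991.

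\bibitem[Alb94]{Alb94} G.~Alberti. On the structure of singular sets of convex functions. \emph{Calc. Var. Partial Differential Equations}, 2:17--27, 1994.

\bibitem[Arr26]{Arr26} A.~Arroyo-Rabasa. Complex-ellipticity, dimensional estimates and plane wave rigidity in $BV^{\mathbb A}$. arXiv:2606.12061, 2026.

\bibitem[AS94]{AS94} G.~Anzellotti and R.~Serapioni. $\mathcal C^k$-rectifiable sets. \emph{J. Reine Angew. Math.}, 453:1--20, 1994.

\bibitem[AT15]{AT15} J.~Azzam and X.~Tolsa. Characterization of $n$-rectifiability in terms of Jones' square function: Part II. \emph{Geom. Funct. Anal.}, 25:1371--1412, 2015.

\bibitem[Cos19]{Cos19} M.~Costabel. On the limit Sobolev regularity for Dirichlet and Neumann problems on Lipschitz domains. \emph{Math. Nachr.}, 292:2165--2173, 2019.

\bibitem[Del21]{Del21} G.~Del~Nin. Rectifiability of the jump set of locally integrable functions. \emph{Ann. Sc. Norm. Super. Pisa Cl. Sci. (5)}, 22:1233--1240, 2021.

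\bibitem[Dem84]{Dem84} F.~Demengel. Fonctions \`a hessien born\'e. \emph{Ann. Inst. Fourier}, 34(2):155--190, 1984.

\bibitem[DG23]{DG23} L.~De~Masi and C.~Gasparetto. Non-rigidity of the absolutely continuous part of $\mathcal A$-free measures. arXiv:2312.06026, 2023.

\bibitem[Dor85]{Dor85} J.~R. Dorronsoro. Mean oscillation and Besov spaces. \emph{Canad. Math. Bull.}, 28:474--480, 1985.

\bibitem[DR16]{DR16} G.~De~Philippis and F.~Rindler. On the structure of $\mathcal A$-free measures and applications. \emph{Ann. of Math. (2)}, 184:1017--1039, 2016.

\bibitem[Fed69]{Fed69} H.~Federer. \emph{Geometric measure theory}. Springer, 1969.

\bibitem[FLP05]{FLP05} I.~Fonseca, G.~Leoni, and R.~Paroni. On Hessian matrices in the space $BH$. \emph{Commun. Contemp. Math.}, 7:401--420, 2005.

\bibitem[Gag57]{Gag57} E.~Gagliardo. Caratterizzazioni delle tracce sulla frontiera relative ad alcune classi di funzioni in $n$ variabili. \emph{Rend. Sem. Mat. Univ. Padova}, 27:284--305, 1957.

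\bibitem[Ghi20]{Ghi20} S.~Ghinassi. Sufficient conditions for $C^{1,\alpha}$ parametrization and rectifiability. \emph{Ann. Acad. Sci. Fenn. Math.}, 45:1065--1094, 2020.

\bibitem[JK95]{JK95} D.~Jerison and C.~E. Kenig. The inhomogeneous Dirichlet problem in Lipschitz domains. \emph{J. Funct. Anal.}, 130:161--219, 1995.

\bibitem[Jon90]{Jon90} P.~W. Jones. Rectifiable sets and the traveling salesman problem. \emph{Invent. Math.}, 102:1--15, 1990.

\bibitem[JW84]{JW84} A.~Jonsson and H.~Wallin. \emph{Function spaces on subsets of $\R^n$}. Math. Rep. 2, Harwood, 1984.

\bibitem[Lie85]{Lie85} G.~M. Lieberman. Regularized distance and its applications. \emph{Pacific J. Math.}, 117:329--352, 1985.

\bibitem[LS24]{LS24} G.~Leoni and D.~Spector. On the trace of $\dot W_a^{m+1,1}(\R_+^{n+1})$. arXiv:2404.18342, 2024.

\bibitem[Rai19]{Rai19} B.~Rai\c{t}\u{a}. Potentials for $\mathcal A$-quasiconvexity. \emph{Calc. Var. Partial Differential Equations}, 58, article 105, 2019.

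\bibitem[Rud55]{Rud55} W.~Rudin. The radial variation of analytic functions. \emph{Duke Math. J.}, 22:235--242, 1955.

\bibitem[Smi70]{Smi70} K.~T. Smith. Formulas to represent functions by their derivatives. \emph{Math. Ann.}, 188:53--77, 1970.

\bibitem[Tol15]{Tol15} X.~Tolsa. Characterization of $n$-rectifiability in terms of Jones' square function: Part I. \emph{Calc. Var. Partial Differential Equations}, 54:3643--3665, 2015.

\bibitem[Usp61]{Usp61} S.~V. Uspenski\u{\i}. Imbedding theorems for classes with weights. \emph{Trudy Mat. Inst. Steklov.}, 60:282--303, 1961.

\end{thebibliography}

\end{document}
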